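\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{mathtools,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Monochromatic Equilateral Triangles and the Brunn--Minkowski Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Write $\chi_{\Delta}(\R^{n})$ for the least number of colors in a coloring of $\R^{n}$ with no monochromatic unit equilateral triangle. By a volume growth argument, we prove that
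\[
\chi_{\Delta}(\R^{n})\geq\left(1+\sqrt{3/2}+o(1)\right)^{n}=(2.22474\ldots+o(1))^{n}.
\]
The best base that follows from earlier work is $2^{1/3}=1.2599\ldots$. For the regular simplex with $k+1$ vertices we obtain the base $1+\sqrt{1+1/k}$, and we show that its limit $2$ as $k\to\infty$ is best possible. The case $k=1$ raises the lower bound for the chromatic number of $\R^{n}$ from $(2+o(1))^{n}$ to $(1+\sqrt{2}+o(1))^{n}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\chi(\R^{n})$ be the chromatic number of the graph on $\R^{n}$ in which two points are adjacent when their distance is $1$. Frankl and Wilson \cite{FW} showed that it is exponentially large in $n$, and for many years the record bounds were
\[
(1.239\ldots+o(1))^{n}\leq\chi(\R^{n})\leq(3+o(1))^{n},
\]
due to Raigorodskii \cite{Rai} and to Larman and Rogers \cite{LR} respectively. Both were improved in 2026, to
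\begin{equation}
(2+o(1))^{n}\leq\chi(\R^{n})\leq\left(\tfrac{3\sqrt{3}}{2}+o(1)\right)^{n}.\label{eq:known}
\end{equation}
Here the upper bound, with base $2.598\ldots$, is due to Hoffman \cite{Hof} (see also \cite{Dav2}). The lower bound is due to Davies \cite{Dav}, who bounded the density of measurable sets avoiding distance $1$ and showed that such bounds carry over to arbitrary colorings.

Euclidean Ramsey theory asks the same question for larger configurations. A \emph{unit $k$-simplex} is a set of $k+1$ points at mutual distance $1$. Let $\chi(\R^{n},\Delta_{k})$ be the least number of colors in a coloring of $\R^{n}$ with no monochromatic unit $k$-simplex, and put $\chi_{\Delta}(\R^{n})=\chi(\R^{n},\Delta_{2})$. Frankl and R\"odl \cite{FR} established exponential growth for every fixed $k$. For triangles, Naslund \cite{Nas} used the slice rank to prove
\[
\chi_{\Delta}(\R^{n})>(1.01446+o(1))^{n}.
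\]
Kupavskii, Sagdeev and Zakharov \cite{KSZ} raised the base to $1.0742$, and Akhiiarov, Koshelev, Kupavskii and Raigorodskii \cite{AKKR} raised it to $1.0939$. Both results rest on \cite[Lemma 2]{KSZ}, which turns unit distance graphs of independence ratio $\psi^{-n}$ into the base $\psi^{1/(k+1)}$ for $k$-simplices. Applied to the graphs of Davies, that lemma gives the strongest earlier bound known to us,
\[
\chi(\R^{n},\Delta_{k})\geq\left(2^{1/(k+1)}+o(1)\right)^{n}.
\]
This base is $1.2599\ldots$ for triangles, and it tends to $1$ as $k$ grows. Our main theorem gives a base larger than $2$ for every $k$.

\begin{thm}\label{thm:main}
For every fixed $k\geq1$,
\[
\chi(\R^{n},\Delta_{k})\geq\left(1+\sqrt{1+1/k}+o(1)\right)^{n}.
\]
In particular,
\[
\chi_{\Delta}(\R^{n})\geq(2.22474\ldots+o(1))^{n}\qquad\text{and}\qquad\chi(\R^{n})\geq(2.41421\ldots+o(1))^{n}.
\]
\end{thm}

The colorings are not assumed to be measurable. Davies \cite{Dav} conjectured that one of the two bases in \eqref{eq:known} is the true one, and Theorem \ref{thm:main} excludes the smaller. In the other direction, Prosanov \cite{Pro} bounded $\chi(\R^{n},\Delta_{k})$ from above with the base $1+\sqrt{2+2/k}$. We improve this for large $k$, showing that Theorem \ref{thm:main} is sharp in the limit.

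\begin{thm}\label{thm:upper}
For every $\delta>0$ there exists $k_{0}$ such that $\chi(\R^{n},\Delta_{k})\leq(2+\delta)^{n}$ for all $k\geq k_{0}$ and all sufficiently large $n$.
\end{thm}

The proof of Theorem \ref{thm:main} is modeled on two older ideas. If a set consists of blocks of diameter less than $1$ at mutual distance more than $1$, then thickening each block by $1/2$ and applying the Brunn--Minkowski inequality bounds its density by $2^{-n}$; see Keleti, Matolcsi, de Oliveira Filho and Ruzsa \cite{KMOR}. As in Blichfeldt's bound for sphere packings \cite{Bli}, one may thicken by almost $1/\sqrt{2}$ instead, since the overlaps then have bounded multiplicity. A color class need not consist of blocks. We show that in high dimension the thickening can nevertheless be carried out in small steps, with new blocks chosen at each step.

\section{Round Distributions}

From now on $k$ is fixed, and we write
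\[
D=\binom{k+1}{2},\qquad\rho=\rho_{k}=\sqrt{\frac{k}{2k+2}},
\]
so that $\rho$ is the radius of the smallest ball containing a unit $k$-simplex. We write $B(z,r)$ for the closed ball, $B_{r}=B(0,r)$, and $|E|$ for Lebesgue measure. For points $x_{0},\dots,x_{k}\in\R^{n}$ let
\[
d(x)=d(x_{0},\dots,x_{k})=\left(\|x_{i}-x_{j}\|^{2}\right)_{i<j}\in\R^{D},
\]
and let $\one=(1,\dots,1)\in\R^{D}$. Most of the argument concerns sets that avoid even approximate simplices.

\begin{defn}
A set $P\subset\R^{n}$ is \emph{$(s,\ell)$-free} if $\|d(x)-s\one\|_{\infty}>\ell$ for all $x_{0},\dots,x_{k}\in P$, not necessarily distinct.
\end{defn}

We will often replace a cloud of points by its center. Given a parameter $0<\theta\leq1/(12D)$, put
\[
\kappa=\theta^{1/\theta^{2}},\qquad V=\theta^{2}\Z\cap[0,1],
\]
and note that $V$ has at most $2/\theta^{2}$ elements.

\begin{defn}
A random vector $X\in\R^{n}$ is \emph{round}, with \emph{center} $c\in\R^{n}$ and \emph{level} $v\in V$, if $\|X-c\|^{2}\leq v$ almost surely and
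\[
\PP\left(\|X-y\|^{2}\leq v-\theta^{2}\right)\leq\theta\qquad\text{for every }y\in\R^{n}.
\]
\end{defn}

The next lemma is an elementary relative of the conditioning used in correlation rounding \cite{RT}. None of its constants depend on $n$.

\begin{lem}\label{lem:round}
Let $z\in\R^{n}$ and $0\leq t\leq0.9$.
\begin{enumerate}
\item[(a)] If $X\in B(z,t)$ almost surely, then there is a closed set $F$ with $\PP(X\in F)\geq\kappa$ such that $X$ conditioned on $X\in F$ is round.
\item[(b)] If $X\in B(z,t)$ almost surely and $X$ is round with center $c$ and level $v$, then $\|z-c\|^{2}+v\leq t^{2}+5\theta$.
\item[(c)] Let $X_{0},\dots,X_{k}$ be independent and round, with a common level $v$ and with centers satisfying $\|c_{i}-c_{j}\|\leq2$. Then with probability at least $1/2$,
\[
\|d(X_{0},\dots,X_{k})-d(c_{0},\dots,c_{k})-2v\one\|_{\infty}\leq12\theta.
\]
\end{enumerate}
\end{lem}

\begin{proof}
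For (a), begin with $c=z$ and $v=\max V$. If some $y$ violates the definition, condition on $\|X-y\|^{2}\leq v-\theta^{2}$ and replace $(c,v)$ by $(y,v-\theta^{2})$. Each step retains more than a $\theta$ fraction of the mass. No step is possible when $v=0$, so there are at most $1/\theta^{2}$ steps.

Now let $X$ be round, and let $u$ be a unit vector. If $\ip{X-c}{u}\geq\theta$ then $\|X-c-\theta u\|^{2}\leq v-\theta^{2}$, so this event has probability at most $\theta$. The same bound holds for $-u$, and for the event $\|X-c\|^{2}\leq v-\theta^{2}$. Hence for each fixed $w\in\R^{n}$, with probability at least $1-3\theta$,
\begin{equation}
\Big|\|X-w\|^{2}-\|c-w\|^{2}-v\Big|\leq\theta^{2}+2\theta\|c-w\|.\label{eq:round}
\end{equation}
Taking $w=z$ gives (b), since $\|c-z\|\leq2$. For (c), apply \eqref{eq:round} to $X_{i}$ with $w=X_{j}$, where $\|c_{i}-X_{j}\|\leq3$, and then to $X_{j}$ with $w=c_{i}$. The error for the pair $i,j$ is at most $2\theta^{2}+10\theta$, and the total failure probability is at most $6D\theta\leq1/2$.
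\end{proof}

\begin{lem}\label{lem:centers}
Let $P$ be $(s,\ell)$-free, where $s,\ell\leq1$, and let $v\in V$. The centers of all round $P$-valued random vectors of level $v$ form an $(s-2v,\ell-12\theta)$-free set. In particular, if there is such a vector, then $|s-2v|>\ell-12\theta$.
\end{lem}

\begin{proof}
Centers with $\|d(c_{0},\dots,c_{k})-(s-2v)\one\|_{\infty}\leq\ell-12\theta$ are within distance $2$ of one another, so Lemma \ref{lem:round}(c) would give points of $P$ with $\|d(x)-s\one\|_{\infty}\leq\ell$. For the last statement take $c_{0}=\dots=c_{k}$.
\end{proof}

\section{The Mean Width}

Let $g$ be a Gaussian vector with distribution $N(0,I_{n}/n)$. For a bounded nonempty set $S\subset\R^{n}$ define
\[
h_{S}(g)=\sup_{x\in S}\ip{x}{g},\qquad M(S)=\mathbb{E}\,h_{S}(g).
\]
Then $M$ is translation invariant, $M(S+B_{t})\leq M(S)+t$, and $M(B_{1})\to1$ as $n\to\infty$. If $S\subset B_{1}$, the Gaussian Poincar\'e inequality shows that $h_{S}(g)$ has variance at most $1/n$. For a bounded nonempty Borel set $F$, the inequalities of Urysohn and of Brunn--Minkowski \cite{Sch} state that
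\begin{equation}
\left(\frac{|F|}{|B_{1}|}\right)^{1/n}\leq\frac{M(F)}{M(B_{1})}\qquad\text{and}\qquad|F+B_{t}|^{1/n}\geq|F|^{1/n}+|B_{t}|^{1/n}.\label{eq:convex}
\end{equation}
The following lemma will bound the size of our blocks.

\begin{lem}\label{lem:width}
Fix $\ell,\beta\in(0,1)$, and let $n$ be sufficiently large. If $S$ is a finite nonempty $(1,\ell)$-free subset of a ball of radius $1/\sqrt{2}$ in $\R^{n}$, then $M(S)\leq\rho+\beta$.
\end{lem}

\begin{proof}
Suppose that $S\subset B_{1/\sqrt{2}}$ and $M(S)>\rho+\beta$. Let $N_{0}=\lceil49/\ell^{2}\rceil$ and $\epsilon=1/N_{0}$. Since $2(1+1/k)\rho^{2}=1$, we may fix an integer $N>N_{0}$ such that
\begin{equation}
2(1+q)(\rho+\beta/2)^{2}>1,\qquad\text{where }q=\frac{N-N_{0}}{kN}.\label{eq:q}
\end{equation}
We will take extreme points of $S$ in $k+1$ random directions, and adjust the correlation of each pair of directions until the corresponding distance is close to $1$.

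\emph{Step 1: Small and large distances.} For a unit vector $y$ let $S_{y}=\{x\in S:\ip{x}{y}\geq\epsilon\}$. As long as some nonempty $S_{y}$ has $M(S_{y})\geq M(S)-\beta\epsilon^{2}$, replace $S$ by $S_{y}-\epsilon y$. This lowers $\max_{x\in S}\|x\|^{2}$ by at least $\epsilon^{2}$, so it happens at most $1/(2\epsilon^{2})$ times. We may therefore assume that $M(S)\geq\rho+\beta/2$, and that $M(S_{y})<M(S)-\beta\epsilon^{2}$ whenever $S_{y}$ is nonempty.

Let $T(g)\in S$ maximize $\ip{\cdot}{g}$. If $T(g)\in S_{y}$ then $h_{S_{y}}(g)=h_{S}(g)$, and by Chebyshev's inequality this has probability $o(1)$, uniformly in $y$ and $S$. Thus for an independent copy $g'$ of $g$, with probability $1-o(1)$ we have $\ip{T(g)}{T(g')}\geq-\epsilon$, and so
\begin{equation}
\|T(g)-T(g')\|^{2}\leq1+2\epsilon.\label{eq:near}
\end{equation}
Suppose instead that $g'=-qg+\sqrt{1-q^{2}}\,g''$, where $g''$ is an independent copy of $g$. Up to errors that tend to $0$ in probability, $\ip{T(g)}{g-g'}$ equals $(1+q)M(S)$, and by symmetry so does $\ip{T(g')}{g'-g}$, while $\|g-g'\|^{2}$ equals $2(1+q)$. By the Cauchy--Schwarz inequality and \eqref{eq:q}, with probability $1-o(1)$,
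\begin{equation}
\|T(g)-T(g')\|^{2}\geq1.\label{eq:far}
\end{equation}

\emph{Step 2: A homogeneous array.} Let $I$ be a disjoint union of sets $I_{ij}=I_{ji}$ of size $N$, one for each pair $0\leq i<j\leq k$. A \emph{box} in $[R]^{I}$ is a product of two-element subsets of $[R]=\{1,\dots,R\}$. The product Ramsey theorem \cite[Section 5.1]{GRS} states that if the boxes are colored, and $R$ is large enough in terms of $\#I$ and the number of colors, then some product of four-element subsets has all of its boxes of one color.

Let $\zeta_{r,a}$, for $r\in I$ and $a\in[R]$, be independent copies of $g$. For $\ba\in[R]^{I}$ and $0\leq i\leq k$ put
\[
g_{i}(\ba)=\frac{1}{\sqrt{kN}}\sum_{j\neq i}\sgn(j-i)\sum_{r\in I_{ij}}\zeta_{r,a_{r}},\qquad x_{i}(\ba)=T(g_{i}(\ba)).
\]
Each $g_{i}(\ba)$ is distributed as $g$. If $i\neq j$ and $\ba,\bb$ agree in exactly $m$ coordinates of $I_{ij}$, then $g_{i}(\ba)$ and $g_{j}(\bb)$ have correlation $-m/(kN)$.

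Identify each box with $\{1,2\}^{I}$, preserving the order in each coordinate, and color it by the Gram matrix of the vectors $x_{i}(\ba)$ with $0\leq i\leq k$ and $\ba$ in the box, rounding every entry down to a multiple of $\epsilon$. The number of colors does not depend on $n$ or $R$, so $R$ can be chosen independently of $n$. For large $n$ we can therefore fix an outcome in which all pairs $x_{i}(\ba),x_{j}(\bb)$ with $i\neq j$ satisfy \eqref{eq:near} when $m=0$ and satisfy \eqref{eq:far} when $m=N-N_{0}$. After an order-preserving relabeling, all boxes in $[4]^{I}$ have the same color.

Any $\ba,\bb\in[3]^{I}$ lie in the box whose $r$th side is $\{a_{r},b_{r}\}$ if $a_{r}\neq b_{r}$, and $\{a_{r},4\}$ otherwise. Hence the rounded value of $\ip{x_{i}(\ba)}{x_{j}(\bb)}$ depends only on $i$, $j$ and the signs of the differences $a_{r}-b_{r}$. If $i\neq j$, only the signs on $I_{ij}$ matter, because every other coordinate is ignored by $x_{i}$ or by $x_{j}$. For $i<j$ and $U\subset I_{ij}$, consider $\ba,\bb\in[3]^{I}$ with $a_{r}=b_{r}$ on $U$ and $a_{r}<b_{r}$ on $I_{ij}\setminus U$. Expanding $\|x_{i}(\ba)-x_{j}(\bb)\|^{2}$ and rounding each inner product gives a number $\phi_{ij}(U)$ that does not depend on the choice of $\ba,\bb$, and
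\begin{equation}
\Big|\|x_{i}(\ba)-x_{j}(\bb)\|^{2}-\phi_{ij}(U)\Big|\leq2\epsilon.\label{eq:phi}
\end{equation}
In particular $\phi_{ij}(\emptyset)\leq1+4\epsilon$, and $\phi_{ij}(U)\geq1-2\epsilon$ when $\#U=N-N_{0}$.

\emph{Step 3: Intermediate distances.} Suppose that $\#U<N-N_{0}$, and choose $J\subset I_{ij}\setminus U$ of size $N_{0}$. Let $\bb=(3,\dots,3)$, and let $\ba$ equal $3$ on $U$ and $1$ elsewhere. Write $\ba^{r,p}$ for $\ba$ with its $r$th coordinate changed to $p$, and set
\[
w_{r}=x_{i}(\ba^{r,3})-x_{i}(\ba^{r,2})\qquad(r\in J).
\]
For $r\neq r'$, the four pairs $(\ba^{r,p},\ba^{r',p'})$ with $p,p'\in\{2,3\}$ have the same sign pattern, so $|\ip{w_{r}}{w_{r'}}|\leq2\epsilon$. As $\|w_{r}\|^{2}\leq2$, every signed sum satisfies
\[
\Big\|\sum_{r\in J}\pm w_{r}\Big\|^{2}\leq2N_{0}+2\epsilon N_{0}^{2}=4N_{0}.
\]
It follows that $\sum_{r\in J}|\ip{w_{r}}{x_{j}(\bb)}|\leq\sqrt{2N_{0}}$, so some term is at most $\sqrt{2\epsilon}$. For this $r$,
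\[
|\phi_{ij}(U\cup\{r\})-\phi_{ij}(U)|\leq2\sqrt{2\epsilon}+2\epsilon\leq5\sqrt{\epsilon}.
\]
Starting from $\emptyset$, add such elements one at a time, and stop at the first set $U_{ij}$ with $\phi_{ij}(U_{ij})\geq1-2\epsilon$. Then $|\phi_{ij}(U_{ij})-1|\leq5\sqrt{\epsilon}$.

Finally, let $\ba^{(i)}$ equal $1$ on $\bigcup_{j>i}(I_{ij}\setminus U_{ij})$ and $3$ elsewhere. By \eqref{eq:phi}, all squared distances between the $k+1$ points $x_{i}(\ba^{(i)})\in S$ are within $7\sqrt{\epsilon}\leq\ell$ of $1$, which is a contradiction.
\end{proof}

\section{From Colorings to Free Sets}

In this section we extract a large $(s,\ell)$-free set from a coloring, with $\ell$ independent of $n$. Let $\Omega=[0,n]^{n}$ and $e(t)=e^{2\pi it}$. The first step is to pass to a measurable set. For $k=1$ such a transfer is due to Davies \cite{Dav}, who used certificates from complete positivity. We use the circle method, which was applied to simplices in dense subsets of $\Z^{n}$ by Magyar \cite{Mag}. We need the large sieve inequality \cite{MV}: if the real numbers $\varphi_{r}$ are $\delta$-separated modulo $1$, then
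\begin{equation}
\sum_{r}\Big|\sum_{y=0}^{m-1}a_{y}e(\varphi_{r}y)\Big|^{2}\leq(m+\delta^{-1})\sum_{y=0}^{m-1}|a_{y}|^{2}.\label{eq:sieve}
\end{equation}

\begin{lem}\label{lem:transfer}
Let $n$ be sufficiently large in terms of $k$. If $\R^{n}$ has a coloring with $\chi$ colors and no monochromatic unit $k$-simplex, then there is a compact set $A\subset\Omega$ with $|A|\geq n^{n}/(2\chi)$ that contains no unit $k$-simplex.
\end{lem}

\begin{proof}
In this proof $n$ is fixed, and implied constants may depend on it.

\emph{Step 1: A weak limit.} Let $\Zh$ be the profinite completion of $\Z$, with its Haar probability measure. Consider a sequence of positive integers $N$ such that every positive integer divides all but finitely many of them, together with sets $A_{N}\subset\Z^{n}\cap N\Omega$ containing no solution of $d(x)=N^{2}\one$. Call $f\colon\Omega\times\Zh^{n}\to[0,1]$ \emph{admissible} if, for some such sequence,
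\begin{equation}
N^{-n}\sum_{x\in A_{N}}\delta_{(x/N,\,x)}\longrightarrow f(x,u)\,dx\,du\qquad\text{weakly}.\label{eq:weak}
\end{equation}
The corresponding measures for the full sets $\Z^{n}\cap N\Omega$ converge to $dx\,du$, so every sequence as above has a subsequence with a limit of this form. Taking $N=j!$ and a largest color class in $N^{-1}\Z^{n}\cap\Omega$, we find an admissible $f$ with $\int f\geq n^{n}/\chi$.

We may arrange that $f$ does not depend on $u$, at a small cost. For $q\geq1$ and $b\in\{0,\dots,q-1\}^{n}$, the function $f_{q,b}(x,u)=f(x,b+qu)$ is admissible, as witnessed by the integers $N/q$ and the sets $\{x\in\Z^{n}:b+qx\in A_{N}\}$. The integrals $\int f_{q,b}$ are at most $n^{n}$ and have average $\int f$, so at least a $1/(3\chi)$ fraction of the $b$ satisfy $\int f_{q,b}\geq2n^{n}/(3\chi)$. By martingale convergence, the average over $b$ of the $L^{1}$ distance between $f_{q,b}$ and $\int f_{q,b}\,du$ tends to $0$ along $q=j!$. Thus we can choose $b=b(q)$ with $\int f_{q,b}\geq2n^{n}/(3\chi)$ so that this distance tends to $0$. Weak limits of admissible functions are admissible, by a diagonal argument. Passing to a subsequential limit, we obtain an admissible function $f=f(x)$ with
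\[
\int f\geq\frac{2n^{n}}{3\chi}.
\]
From here on $A_{N}$ denotes a sequence satisfying \eqref{eq:weak} for this $f$.

\emph{Step 2: Counting simplices.} For $\omega\in(\R/\Z)^{D}$ let
\[
S_{N}(\omega)=N^{-(k+1)n}\sum_{x_{0},\dots,x_{k}\in A_{N}}e(\omega\cdot d(x)).
\]
Since $d(x)=N^{2}\one$ has no solution in $A_{N}$,
\begin{equation}
N^{2D}\int S_{N}(\omega)\,e(-N^{2}\omega\cdot\one)\,d\omega=0.\label{eq:count}
\end{equation}
By Dirichlet's theorem we can write $\omega=\alpha+\xi/N^{2}$, where $\alpha_{ij}\in\Q/\Z$ has order $q_{ij}\leq N$ and $|\xi_{ij}|\leq N/q_{ij}$. Choose a representation with each $q_{ij}$ least. Every fixed pair $(\alpha,\xi)\in(\Q/\Z)^{D}\times\R^{D}$ is then a chosen representation for all large $N$. Put $W_{ij}=q_{ij}(1+|\xi_{ij}|)\leq2N$. We claim that
\begin{equation}
S_{N}(\omega)=O\big(W_{ij}^{-n/2}\big)\qquad\text{for each }i<j.\label{eq:minor}
\end{equation}

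Drop the subscripts, and consider the matrix $(e(-2\omega xy))$ indexed by the integers $0\leq x,y\leq nN$. Divide its rows into $O(1)$ intervals of length at most $N/8$. Suppose that $x,x'$ lie in one interval, and that $h\omega$ is within $1/(4N)$ of an integer, where $h=2(x-x')$. Since $|h\xi|/N^{2}\leq1/(4q)$ and $1/(4N)\leq1/(4q)$, we must have $q\mid h$, and then $|h\xi|\leq N/4$. As also $|h|\leq N/4$, there are $O(N/W)$ such $x'$ for each $x$. The rows can thus be partitioned into $O(N/W)$ classes, in each of which the numbers $2\omega x$ are $1/(4N)$-separated modulo $1$. By \eqref{eq:sieve}, the matrix has operator norm $O(N/\sqrt{W})$. When all variables other than $x_{i},x_{j}$ are fixed, the sum in $S_{N}$ is the bilinear form of the $n$th tensor power of this matrix, evaluated at two vectors with entries of modulus at most $1$. It is therefore $O(N^{2n}W^{-n/2})$, which proves \eqref{eq:minor}.

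By \eqref{eq:minor} we have $S_{N}(\omega)=O\big(\prod_{i<j}W_{ij}^{-n/(2D)}\big)$, and for $n>4D$ this majorant is integrable on $(\Q/\Z)^{D}\times\R^{D}$. For fixed $\alpha$ and $\xi$, we have $e(-N^{2}\alpha\cdot\one)=1$ for large $N$, and \eqref{eq:weak} gives $S_{N}(\alpha+\xi/N^{2})\to G(\alpha)^{n}\widehat{H}(\xi)$, where
\[
G(\alpha)=\int_{\Zh^{k+1}}e\Big(\sum_{i<j}\alpha_{ij}(u_{i}-u_{j})^{2}\Big)du,\qquad\widehat{H}(\xi)=\int e(\xi\cdot d(x))\prod_{i=0}^{k}f(x_{i})\,dx.
\]
The case $\alpha=0$ shows that $\widehat{H}$ is integrable, so the image of $\prod_{i}f(x_{i})\,dx$ under $d$ has a continuous density $H$. Dominated convergence in \eqref{eq:count} and Fourier inversion now give
\[
H(\one)\sum_{\alpha}G(\alpha)^{n}=0.
\]

If $2\alpha=0$, the integrand of $G(\alpha)$ is a character, so $G(\alpha)\in\{0,1\}$; also $G(0)=1$. Otherwise let $q\geq2$ be the largest order of a coordinate $2\alpha_{ij}$. The kernel $e(-2\alpha_{ij}uu')$ has operator norm $q^{-1/2}$ on $L^{2}(\Zh)$, so $|G(\alpha)|\leq q^{-1/2}$. Each $q$ arises from at most $(2q^{2})^{D}$ values of $\alpha$, and hence
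\[
\Big|\sum_{\alpha}G(\alpha)^{n}\Big|\geq1-\sum_{q\geq2}(2q^{2})^{D}q^{-n/2}>0
\]
for large $n$. We conclude that $H(\one)=0$.

\emph{Step 3: Density points.} Extend $f$ by zero, and let $\Phi(y_{1},\dots,y_{k})=\int f(x)\prod_{i=1}^{k}f(x+y_{i})\,dx$. This function is continuous and nonnegative, and $H$ is the density of the image of $\Phi(y)\,dy$ under $y\mapsto d(0,y_{1},\dots,y_{k})$. That map is a submersion wherever $y_{1},\dots,y_{k}$ are linearly independent. So if $\Phi(y)>0$ for some unit simplex $0,y_{1},\dots,y_{k}$, then $H$ is bounded below by a positive constant near $\one$, which is false. On the other hand, if $x_{0},\dots,x_{k}$ are Lebesgue density points of $\{f>0\}$, then most small translates of this tuple lie in $\{f>0\}$, and so $\Phi(x_{1}-x_{0},\dots,x_{k}-x_{0})>0$. Hence the set of density points contains no unit $k$-simplex. Its measure is at least $\int f$, and we take $A$ to be a large enough compact subset of it.
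\end{proof}

A compact set with no unit simplex is $(1,\ell)$-free for some $\ell>0$, but this $\ell$ could be arbitrarily small. To widen the gap we use the smoothness of distance distributions in high dimension, a phenomenon familiar from the work of Bourgain \cite{Bou} and of Mattila and Sj\"olin \cite{MS}.

\begin{lem}\label{lem:gap}
For every $0<\tau<1/10$ there exist $\ell,\gamma\in(0,1)$ such that the following holds for sufficiently large $n$. If $A\subset\Omega$ is compact, contains no unit $k$-simplex, and has $|A|\geq(n/3)^{n}$, then for some $s\in[1-4\tau^{2},1]$ there is a finite $(s,\ell)$-free set $P\subset[-1,n+1]^{n}$ with
\[
|P+B_{3\tau}|\geq\gamma|A|.
\]
\end{lem}

\begin{proof}
Let $\lambda=\tau/4$, $\ell=\lambda^{2}/(300D)$, $\theta=\ell/12$ and $K=n/\lambda^{2}$. Let $Y$ be the set of $y$ with $|A\cap B(y,\tau)|\geq|B_{\lambda}|$. Since $\int|A\cap B(y,\tau)|\,dy=|A||B_{\tau}|$, for large $n$ we have
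\[
|Y|\geq|A|-4^{-n}(n+2)^{n}\geq|A|/2.
\]
For $y\in Y$, Lemma \ref{lem:round} gives a set $A_{y}\subset A\cap B(y,\tau)$ whose uniform distribution is round, with a center $c(y)$ and a level $v(y)$ satisfying
\[
\|y-c(y)\|^{2}+v(y)\leq\tau^{2}+5\theta\leq2\tau^{2}.
\]
The ball $B_{\lambda}$ contains a cube of side $2\lambda/\sqrt{n}$, so $|A_{y}|\geq\kappa|B_{\lambda}|\geq K^{-n/2}$ for large $n$.

Take any $y_{0},\dots,y_{k}\in Y$, and let $X_{i}$ be independent and uniform on $A_{y_{i}}$. Put $\widehat{H}(\xi)=\mathbb{E}\,e(\xi\cdot d(X))$. By Plancherel's theorem, the kernel $e(-2\xi_{ij}\ip{x}{x'})$ has operator norm $|2\xi_{ij}|^{-n/2}$ on $L^{2}(\R^{n})$. Conditioning on all variables other than $X_{i},X_{j}$ gives $|\widehat{H}(\xi)|\leq|2\xi_{ij}|^{-n/2}(|A_{y_{i}}||A_{y_{j}}|)^{-1/2}$, and therefore
\[
|\widehat{H}(\xi)|\leq\min\left\{1,\,(K/\|\xi\|_{\infty})^{n/2}\right\}.
\]
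With $p=\lceil n/4\rceil$, it follows for large $n$ that
\[
\int_{\R^{D}}\|\xi\|_{\infty}^{p}|\widehat{H}(\xi)|\,d\xi\leq D2^{D}K^{D+p}\left(\frac{1}{D+p}+\frac{1}{n/2-p-D}\right)\leq(2K)^{D}K^{p}.
\]
So $d(X)$ has a density $H$ with $p$ continuous derivatives. Because $A$ is compact and has no unit simplex, $H$ vanishes on a neighborhood of $\one$, and so all of its derivatives vanish at $\one$. For $\|h\|_{\infty}\leq2\ell$, Taylor's theorem and the bound $p!\geq(p/e)^{p}$ yield
\[
H(\one+h)\leq(2K)^{D}\frac{(4\pi D\ell K)^{p}}{p!}\leq(2K)^{D}\left(\frac{16\pi eD\ell}{\lambda^{2}}\right)^{p}\leq(2K)^{D}2^{-p}.
\]
Hence $\PP(\|d(X)-\one\|_{\infty}\leq2\ell)<1/2$ for large $n$.

Comparing this with Lemma \ref{lem:round}(c), we see that for each $v\in V$ the bounded set $\{c(y):y\in Y,\ v(y)=v\}$ is $(1-2v,\ell)$-free. Let $P_{v}$ be a finite $\tau$-net in it. The sets $P_{v}+B_{3\tau}$ with $v\leq2\tau^{2}$ cover $Y$, so one of them has measure at least $\theta^{2}|A|/4$. All the centers lie within $3\tau$ of $\Omega$, and the lemma follows.
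\end{proof}

\section{Main Result}

Theorem \ref{thm:main} will follow from the next proposition. It says that, up to radius nearly $\sqrt{s/2}$, the neighborhoods of a free set grow essentially as fast as those of a ball of radius $\rho$.

\begin{prop}\label{prop:growth}
Fix $\ell,\beta\in(0,1)$. There exist $\theta\in(0,1/12]$ and $\gamma>0$ such that the following holds for sufficiently large $n$. Let $P\subset\R^{n}$ be a finite nonempty $(s,\ell)$-free set with $s\leq1$, and let $t>0$ satisfy $t^{2}\leq s/2-\beta$. Then
\[
|P+B_{t+\theta}|\geq\gamma\left(1+\frac{\theta}{\rho+t+2\beta}\right)^{n}|P+B_{t}|.
\]
\end{prop}

\begin{proof}
Let $\eta=\ell/20$ and $J=4/\eta^{2}$. Choose $0<\theta\leq1/(12D)$ so small that
\[
9\theta\leq\eta^{2}/8,\qquad12J\theta\leq\ell/2,\qquad9J\theta\leq\beta/2,
\]
and put $L=\lceil2/\kappa\rceil$.

\emph{Step 1: Bounding the overlaps.} We construct finite sets $P_{j}$, Borel sets $E_{j}$, and numbers $s_{j}\leq1$ and $t_{j}\geq0$, such that $P_{j}$ is $(s_{j},\ell-12j\theta)$-free and
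\begin{equation}
\begin{gathered}
E_{j}\subset(P+B_{t})\cap(P_{j}+B_{t_{j}}),\qquad|E_{j}|\geq(\theta^{2}/4)^{j}|P+B_{t}|,\\
t_{j}^{2}\leq t^{2}-j\eta^{2}/8,\qquad s_{j}/2-t_{j}^{2}\geq\beta-9j\theta.
\end{gathered}\label{eq:invariants}
\end{equation}
Begin with $P_{0}=P$, $E_{0}=P+B_{t}$, $s_{0}=s$ and $t_{0}=t$. Call $z\in E_{j}$ \emph{crowded} if $B(z,t_{j}+2\theta)$ contains $L$ points of $P_{j}$ at mutual distances greater than $\eta$. We stop if the crowded points have measure less than $|E_{j}|/2$.

Suppose that we do not stop. For every subset of $P_{j}$ whose uniform distribution is round, fix one center and level, and let $Q_{v}$ be the finite set of chosen centers of level $v$. If $z$ is crowded, apply Lemma \ref{lem:round}(a) to the uniform distribution on the corresponding $L$ points. At least $\kappa L\geq2$ of them survive the conditioning, so the level of the surviving subset is $v\geq\eta^{2}/4$. By Lemma \ref{lem:round}(b), its center $c\in Q_{v}$ satisfies
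\[
\|z-c\|^{2}\leq(t_{j}+2\theta)^{2}+5\theta-v\leq t_{j}^{2}+9\theta-v.
\]
There are at most $2/\theta^{2}$ levels, so for some $v\geq\eta^{2}/4$ the choice
\[
P_{j+1}=Q_{v},\quad s_{j+1}=s_{j}-2v,\quad t_{j+1}^{2}=t_{j}^{2}+9\theta-v,\quad E_{j+1}=E_{j}\cap(P_{j+1}+B_{t_{j+1}})
\]
gives $|E_{j+1}|\geq\theta^{2}|E_{j}|/4$. The conditions \eqref{eq:invariants} then hold for $j+1$, and $P_{j+1}$ has the required freeness by Lemma \ref{lem:centers}.

Since $t^{2}<1/2$, the process stops at some $j<J$. Write $Q=P_{j}$, $\sigma=s_{j}$ and $u=t_{j}$, and let $E$ be the set of points of $E_{j}$ that are not crowded. Then $Q$ is $(\sigma,\ell/2)$-free, $\beta\leq\sigma\leq1$, $u\leq t$, and
\begin{equation}
|E|\geq\tfrac{1}{2}(\theta^{2}/4)^{J}|P+B_{t}|.\label{eq:E}
\end{equation}

\emph{Step 2: Choosing blocks.} Partition $E$ into Borel sets $E(x)\subset B(x,u)$, for $x\in Q$. Give $x$ the weight $|E(x)|$, and discard the points of weight zero. Put $r=\sqrt{\sigma/2}$. For $i=1,2,\dots$, as long as points remain, choose a ball $B(y_{i},r)$ in which the remaining points have the largest possible total weight. Let $S_{i}$ and $S_{i}'$ be the sets of remaining points in $B(y_{i},r)$ and in $B(y_{i},r+\eta)$ respectively, and delete $S_{i}'$. Points from different blocks $S_{i}$ are then at distance greater than $\eta$.

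We claim that $S_{i}$ carries at least a $\kappa$ fraction of the weight of $S_{i}'$. Apply Lemma \ref{lem:round}(a) to the normalized weights on $S_{i}'$. We obtain a subset with at least a $\kappa$ fraction of the weight, on which the distribution is round. By Lemma \ref{lem:round}(b), its level satisfies $v\leq(r+\eta)^{2}+5\theta$, and so
\[
2v-\sigma\leq4\eta+10\theta<\ell/2-12\theta.
\]
But $|2v-\sigma|>\ell/2-12\theta$ by Lemma \ref{lem:centers}, and hence $2v<\sigma$. This subset therefore lies in a ball of radius $r$, and the claim follows from the choice of $y_{i}$. Writing $F_{i}=\bigcup_{x\in S_{i}}E(x)$, we deduce that
\begin{equation}
\sum_{i}|F_{i}|\geq\kappa|E|.\label{eq:blocks}
\end{equation}

\emph{Step 3: Thickening the blocks.} The set $\sigma^{-1/2}S_{i}$ is $(1,\ell/2)$-free and lies in a ball of radius $1/\sqrt{2}$, so Lemma \ref{lem:width} gives $M(S_{i})\leq\rho+\beta$. As $F_{i}\subset S_{i}+B_{t}$, the first inequality in \eqref{eq:convex} shows that $|F_{i}|\leq|B_{\rho+t+2\beta}|$ for large $n$. The second then gives
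\begin{equation}
|F_{i}+B_{\theta}|\geq\left(1+\frac{\theta}{\rho+t+2\beta}\right)^{n}|F_{i}|.\label{eq:BM}
\end{equation}

No point lies in $L$ of the sets $F_{i}+B_{\theta}$. Indeed, such a point would be within $\theta$ of some $z\in E$, and each of the $L$ corresponding blocks $S_{i}$ would meet $B(z,u+2\theta)$, making $z$ crowded. All the sets $F_{i}+B_{\theta}$ lie in $P+B_{t+\theta}$, so
\[
L\,|P+B_{t+\theta}|\geq\sum_{i}|F_{i}+B_{\theta}|.
\]
Together with \eqref{eq:E}, \eqref{eq:blocks} and \eqref{eq:BM}, this proves the proposition with $\gamma=\kappa(\theta^{2}/4)^{J}/(2L)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $0<\tau<1/10$, let $n$ be large, and write $\chi=\chi(\R^{n},\Delta_{k})$. We may assume that $\chi\leq3^{n}/2$. Lemmas \ref{lem:transfer} and \ref{lem:gap} provide a finite $(s,\ell)$-free set $P\subset[-1,n+1]^{n}$ with $1-4\tau^{2}\leq s\leq1$ and
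\[
|P+B_{3\tau}|\geq\gamma_{1}\frac{n^{n}}{\chi},
\]
where $\ell$ and $\gamma_{1}>0$ depend only on $k$ and $\tau$. Apply Proposition \ref{prop:growth} with $\beta=\tau^{2}$ at the radii $t=3\tau,\,3\tau+\theta,\,3\tau+2\theta,\dots$, until the first radius $t_{*}$ with $t_{*}^{2}>1/2-3\tau^{2}$ is reached. Then $t_{*}\leq1$, the number of applications does not depend on $n$, and the growth factors telescope. So for some $\gamma_{2}>0$ independent of $n$,
\[
e^{4}n^{n}\geq(n+4)^{n}\geq|P+B_{t_{*}}|\geq\gamma_{2}\left(\frac{\rho+t_{*}+2\tau^{2}}{\rho+3\tau+2\tau^{2}}\right)^{n}\frac{n^{n}}{\chi}.
\]
It follows that
\[
\liminf_{n\to\infty}\chi(\R^{n},\Delta_{k})^{1/n}\geq\frac{\rho+\sqrt{1/2-3\tau^{2}}}{\rho+3\tau+2\tau^{2}}.
\]
As $\tau\to0$, the right-hand side tends to $1+1/(\sqrt{2}\rho)=1+\sqrt{1+1/k}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
As in \cite{Dav2}, the color classes are built from randomly placed balls. By compactness it suffices to color an arbitrary finite set $W\subset\R^{n}$. Fix $0<\epsilon<1/10$, and put
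\[
r=\frac{1}{\sqrt{2}}-\epsilon,\qquad\lambda=\frac{(1-\epsilon)^{n}}{|B_{\sqrt{2}}|},\qquad m=\left\lceil\frac{n^{2}}{\lambda|B_{r-\epsilon}|}\right\rceil.
\]
As $n\to\infty$ we have $m^{1/n}\to\sqrt{2}/((1-\epsilon)(r-\epsilon))$. This limit is less than $4$, and it is less than $2+\delta$ if $\epsilon$ is small enough.

Take $m$ independent Poisson processes of intensity $\lambda$ in $\R^{n}$, and let $\Gamma$ be a maximal $\epsilon$-separated subset of $\R^{n}$. Choose an integer $J$ with $(1-\epsilon)^{J}<\epsilon/56$. Call $y\in\Gamma$ \emph{bad} if no process has a point in $B(y,r-\epsilon)$, or if some process has at least $J$ points in $B(y,\sqrt{2})$. For large $n$, the probability that $y$ is bad is at most
\[
e^{-n^{2}}+m(1-\epsilon)^{Jn}\leq2(\epsilon/14)^{n}.
\]
This event is independent of the family of events attached to points of $\Gamma$ outside $B(y,3)$, and $B(y,3)$ contains at most $(7/\epsilon)^{n}$ points of $\Gamma$. The product of these two bounds is less than $1/e$ for large $n$. By the Lov\'asz local lemma \cite[Corollary 5.1.2]{AS}, there is an outcome with no bad point within distance $2$ of $W$.

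Give each $x\in W$ the index of a process that has a point within distance $r$ of $x$. Suppose that some unit $k$-simplex is monochromatic, and choose $y\in\Gamma$ within $\epsilon$ of its circumcenter. The points of the process that are responsible for its color lie within $\epsilon+\rho_{k}+r\leq\sqrt{2}$ of $y$, so there are fewer than $J$ of them. Hence at least $(k+1)/J$ vertices lie in a single ball of radius $r$. Since $\rho_{j}\to1/\sqrt{2}>r$ as $j\to\infty$, this is impossible once $k$ is large in terms of $\epsilon$.
\end{proof}

\end{document}
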